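\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}

\def\FF{\mathbb{F}}\def\GG{\mathbb{G}}\def\SS{\mathbb{S}}
\def\ZZ{\mathbb{Z}}\def\QQ{\mathbb{Q}}\def\WW{\mathbb{W}}
\def\HH{\mathbb{H}}\def\DD{\mathbb{D}}
\def\bE{\mathbf{E}}\def\bW{\mathbf{W}}\def\mm{\mathfrak{m}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}\def\cE{\mathcal{E}}\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}\def\cM{\mathcal{M}}\def\cP{\mathcal{P}}
\def\cT{\mathcal{T}}\def\cU{\mathcal{U}}
\def\sC{\mathsf{C}}\def\sL{\mathsf{L}}\def\sN{\mathsf{N}}
\def\sO{\mathsf{O}}\def\sP{\mathsf{P}}\def\sQ{\mathsf{Q}}
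\def\sR{\mathsf{R}}\def\sT{\mathsf{T}}\def\sZ{\mathsf{Z}}
\def\uH{\underline{H}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\map}{map}\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\holim}{holim}\DeclareMathOperator{\cof}{cof}

\begin{document}
\title[Topological resolutions of the $K(n)$-local sphere]
{Topological resolutions of the $K(n)$-local sphere: duality at $n=p=2$,
and existence at all heights and primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a duality resolution of the $K(2)$-local sphere at the prime $2$.
It has length four, begins with $E^{hG_{48}}$, and ends with
$\Sigma^{48}E^{hG_{48}}$. The duality resolutions previously available at this
prime resolve only the fixed points of the norm one subgroups. We also prove
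that, for every height $n$ and every prime $p$, the $K(n)$-local sphere has a
resolution of length $n^2$ by finite wedges of spectra $E^{hP}$ with $P$ a finite
$p$-group, and that this length is optimal. Both results are obtained by
attaching cells in an auxiliary category with connective mapping spectra, so no
Toda brackets have to be computed.
\end{abstract}

\maketitle

The $K(n)$-local sphere is the homotopy fixed point spectrum $E^{h\GG_n}$ for the
action of the Morava stabilizer group on Morava $E$-theory $E=E_n$ \cite{DH}. The
group $\GG_n$ is a compact $p$-adic analytic group of dimension $n^2$, and direct
calculation with it is difficult, above all when it contains $p$-torsion. Its
finite subgroups $F$ are much more tractable. One therefore wants to build
$L_{K(n)}S^0$ from the spectra $E^{hF}$ in finitely many steps. Such a
construction is called a finite resolution; see Definition \ref{def:res}, and
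\cite{BB} for a survey.

The first example is the fiber sequence
$$
L_{K(1)}S^0\longrightarrow KO\xrightarrow{\ \psi^3-1\ }KO
$$
at $p=2$. At $n=2$ and $p=3$, Goerss, Henn, Mahowald and Rezk \cite{GHMR} found a
symmetric resolution of $E^{h\GG_2^1}$, where $\GG_2^1$ is the kernel of the
reduced determinant. They called it the duality resolution, and by doubling it
they resolved the sphere.

At $n=p=2$, Bobkova and Goerss \cite{BG} realized the algebraic duality resolution
of \cite{Beaudry} as a resolution of spectra
$$
E^{h\SS_2^1}\to E^{hG_{24}}\to E^{hC_6}\to E^{hC_6}\to\Sigma^{48}E^{hG_{24}}.
$$
Beaudry, Bobkova and Henn \cite{BBH} later incorporated the Galois group and
obtained a resolution of $E^{h\GG_2^1}$ with terms $E^{hG_{48}}$, $E^{hG_{12}}$,
$E^{hG_{12}}$ and $\Sigma^{48}E^{hG_{48}}$. Neither reaches the sphere. The last
remark of \cite{BG} doubts that the resolution can be doubled, and \cite{BBH}
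states that it cannot. Henn's centralizer resolution \cite{HennCent} does resolve
the sphere, but it does not have the symmetric shape of a duality resolution.

Our first theorem supplies a duality resolution of the sphere itself. The finite
subgroups are recalled in Section \ref{sec:first}; subscripts give their orders.

\begin{thm}\label{thm:duality}
Let $n=p=2$. There is a resolution
\begin{equation*}\tag{A}
L_{K(2)}S^0\to E^{hG_{48}}\to
\begin{array}{c}E^{hG_{12}}\\ \vee\\ E^{hG_{12}}\end{array}\to
\begin{array}{c}E^{hG_{12}}\\ \vee\ \cL\ \vee\\ E^{hG_{12}}\end{array}\to
\begin{array}{c}E^{hG_{12}}\\ \vee\\ E^{hG_{12}}\end{array}\to
\Sigma^{48}E^{hG_{48}}.
\end{equation*}
Here $\cL$ is the cofiber of a map $E^{hC_8}\to E^{hG_4}$, and
$\cL\vee\cL\simeq(E\wedge S^{1-\sigma})^{hC_4}$ for the sign representation
$\sigma$ of $C_4$. There is also a resolution
\begin{equation*}\tag{B}
L_{K(2)}S^0\to E^{hG_{48}}\to
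\begin{array}{c}E^{hG_{12}}\\ \vee\\ E^{hC_8}\end{array}\to
\begin{array}{c}E^{hG_{12}}\\ \vee\\ E^{hG_4}\end{array}\to
\begin{array}{c}E^{hG_{12}}\\ \vee\\ E^{hG_{12}}\end{array}\to
\Sigma^{48}E^{hG_{48}}.
\end{equation*}
In both, the first map is the unit.
\end{thm}

Resolution (A) is the symmetric one. Resolution (B) gives up the symmetry in order
to use only suspensions of fixed point spectra. Neither is a doubling: a doubled
resolution would contain four suspensions of $E^{hG_{48}}$, whereas these contain
two, together with a term coming from $C_8$.

Above height two, finite resolutions of the sphere were constructed by Henn
\cite{HennRes} when $p-1$ does not divide $n$, and when $n=p-1$ with $p$ odd. Their
terms involve summands of wedges of copies of $E$. To our knowledge existence was
open in the remaining cases, and in particular for every $n\geq3$ at $p=2$. Our
second theorem settles all cases.

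\begin{thm}\label{thm:general}
Let $p$ be any prime, let $n\geq1$, and let $G\subseteq\GG_n$ be a closed subgroup
of dimension $d$. There is a resolution
$$
E^{hG}\to\cE_0\to\cE_1\to\cdots\to\cE_d
$$
in which each $\cE_s$ is a retract of a finite wedge of spectra $E^{hP}$, for
finite $p$-subgroups $P\subseteq G\cap\SS_n$. Moreover:
\begin{enumerate}
\item If $G$ has $\ZZ_p$ as a quotient, the $\cE_s$ can be taken to be finite
wedges of such spectra $E^{hP}$, with no retracts and no suspensions. This applies
to $E^{h\GG_n}=L_{K(n)}S^0$, with $d=n^2$.
\item If $G\subseteq\SS_n$, the $\cE_s$ can be taken to be finite wedges of even
suspensions of spectra $E^{hF}$, for finite subgroups $F\subseteq G$.
\item Every resolution of $E^{hG}$ by retracts of finite wedges of suspensions of
spectra $E^{hF}$, with $F\subseteq\GG_n$ finite, has length at least $d$.
\end{enumerate}
\end{thm}

The argument has three parts.

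First, in Section \ref{sec:algebra}, we resolve the constant coefficient system on
an orbit category of $G$. Modules over orbit categories are classical \cite{Luck}.
For profinite groups, finite length complexes of permutation modules are due to
Symonds \cite{Symonds}, and Henn's resolutions rest on a related relative
homological algebra. Our algebra is a variant of theirs. We give full proofs
because we need the sharp length and coefficients twisted by the Galois group.

Second, in Section \ref{sec:topology}, we realize these algebraic resolutions. The
constructions of \cite{GHMR} and \cite{BG} take place in the $K(n)$-local category
and use knowledge of $\pi_*E^{hF}$ to remove obstructions. We instead attach
cells, in the manner of Wall \cite{Wall}, in a stable category where the maps
between orbits form connective spectra. Only afterwards do we apply an exact
functor to $K(n)$-local spectra. This proves Theorem \ref{thm:general}.

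Third, in Sections \ref{sec:first} and \ref{sec:top}, we choose the cells
explicitly at $n=p=2$. The top cell is induced from the sphere of the adjoint
representation of $G_{48}$. The number $48$ then comes from the calculation of
Beaudry, Goerss, Hopkins and Stojanoska \cite{BGHS}, which explained an earlier
theorem of Bobkova \cite{Bobkova}.

Section \ref{sec:recollections} fixes notation and collects the background.

\tableofcontents

\section{Recollections on the $K(n)$-local category}\label{sec:recollections}

\subsection{Fixed point spectra}
Let $q=p^n$. Fix a formal group of height $n$ over $\FF_p$ all of whose
automorphisms are defined over $\FF_q$. Write $\SS_n$ for its automorphism group,
$\Gal=\Gal(\FF_q/\FF_p)$, and $\GG_n=\SS_n\rtimes\Gal$. The Sylow pro-$p$-subgroup
$S_n$ of $\SS_n$ is normal in $\GG_n$, with quotient $\FF_q^\times\rtimes\Gal$. The
reduced determinant is a surjection $\GG_n\to\ZZ_p$.

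Let $\WW=W(\FF_q)$, let $\mm\subset E_0$ be the maximal ideal, and let
$u\in E_{-2}$ be a unit. Smash products of $K(n)$-local spectra are localized, and
$E_*X=\pi_*L_{K(n)}(E\wedge X)$. We write $\map$ for continuous maps and $F(-,-)$
for mapping spectra. We use the following facts; see \cite{DH}, \cite[\S5.4]{Rognes}
and \cite[\S1]{BG}.

\begin{itemize}
\item[(E1)] For closed subgroups $H$, the assignment $\GG_n/H\mapsto E^{hH}$ is a
contravariant functor to $K(n)$-local $E_\infty$-rings. The spectrum $E^{hH}$ is
the localized colimit of the $E^{hU}$ over open $U\supseteq H$. For finite $H$ it
is the usual homotopy fixed point spectrum.
\item[(E2)] $E_*E^{hH}\cong\map(\GG_n/H,E_*)$.
\item[(E3)] If $U$ is open in $H$, the canonical map
$E\wedge_{E^{hH}}E^{hU}\to\prod_{H/U}E$ is an equivalence.
\item[(E4)] Let $\bW$ be the \'etale extension of the $p$-complete sphere with
$\pi_0\bW=\WW$. There is a $\Gal$-equivariant $E_\infty$-map $\bW\to E^{h\SS_n}$
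lifting $\WW\subseteq E_0$. (The map on $\pi_0$ is in \cite[\S1.6]{BG}, and it
lifts uniquely by \cite[\S7.5]{Lurie}.)
\end{itemize}

\begin{defn}\label{def:res}
A \emph{resolution} of length $\ell$ of a $K(n)$-local spectrum $X$ is a sequence
$X\to\cE_0\to\cdots\to\cE_\ell$ obtained by splicing cofiber sequences
$$
X_s\to\cE_s\to X_{s+1},\qquad X_0=X,\quad X_{\ell+1}\simeq *,
$$
each of which induces a short exact sequence on $E_*$.
\end{defn}

Such a diagram determines a tower of fibrations with $X$ at the top and layers
$\Sigma^{-s}\cE_s$. Thus all compositions and Toda brackets vanish, and we have a
resolution in the sense of \cite{BG}.

\subsection{Analytic groups}
Closed subgroups of $\GG_n$ and their quotients are compact $p$-adic analytic
groups. Such a group has an open normal torsion-free pro-$p$-subgroup, and its
completed group ring is Noetherian. An analytic pro-$p$-group has finitely many
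conjugacy classes of finite subgroups. If $U$ is a torsion-free analytic
pro-$p$-group, then $U$ is a Poincar\'e duality group of dimension $\dim U$, and
$\FF_q[[U]]$ has global dimension $\dim U$. See \cite{DDMS}, \cite{Lazard},
\cite{Serre} and \cite{Brumer}. It follows that a finitely generated
$\WW[[U]]$-module without $p$-torsion has projective dimension at most $\dim U$.

The following criterion rests on Serre's method of tensor induction; compare
\cite[Theorem 5.2]{Symonds}.

\begin{lem}\label{lem:free}
Let $S$ be an analytic pro-$p$-group and $U$ an open normal torsion-free subgroup.
Let $B$ be a finitely generated $\WW[[S]]$-module which is free over $\WW[[U]]$,
and let $N$ be the Pontryagin dual of $B/p$. Then $B$ is free if either
\begin{enumerate}
\item[(a)] $B$ has finite projective dimension, or
\item[(b)] $H^i(F,N)=0$ for all finite $F\subseteq S$ and all $i>0$.
\end{enumerate}
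If $B$ is free, then an injection $B\to B'$ which splits over $U$ splits over $S$.
\end{lem}

\begin{proof}
Suppose that $H^i(S,N)=0$ for large $i$, as is the case under (a). Since $N$ is
$U$-acyclic, $H^*(S,N)=H^*(S/U,N^U)$. An $\FF_p$-representation of a finite
$p$-group whose cohomology vanishes in one positive degree is free. Hence
$H^1(S,N)=0$, and dually $H_1(S,B/p)=0$. As $B$ has no $p$-torsion, it is free.

Now assume (b). Choose a finite resolution of $\FF_p$ by finitely generated free
$\FF_p[[U]]$-modules. Take its completed tensor power indexed by $S/U$, with $S$
acting through $S\to U\wr\Sigma_{[S:U]}$. This is a resolution of $\FF_p$ of finite
length, split over $\FF_p$. Each term has the form $\FF_p[[Y]]$, where $Y$ is a
profinite $S$-set on which $U$ acts freely. Indeed, the Koszul signs define
characters of open subgroups of $S$ with values in $\FF_p^\times$, and these are
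trivial.

So $N$ has a finite resolution by modules $\map(Y,N)$, and it suffices to show
that these are $S$-acyclic. The group $H^i(S,\map(Y,N))$ is a module over the ring
$\map(Y/S,\FF_p)$. Cohomology commutes with filtered colimits, so the localization
of this module at the orbit of $y$ is
$$
H^i(S,\map(Sy,N))=H^i(S_y,N).
$$
The stabilizer $S_y$ is finite, so this vanishes for $i>0$.

For the last statement, write the identity of the free module $B$ as the trace
$\mathrm{tr}_U^S(\vartheta)$ of a $U$-endomorphism $\vartheta$. If $r$ is a
$U$-retraction, then $\mathrm{tr}_U^S(\vartheta r)$ is an $S$-retraction.
\end{proof}

\section{Algebraic resolutions}\label{sec:algebra}

In this section and the next, $G$ is either a closed subgroup of $\GG_n$ or, when
$p=2$, the group $\GG_n/\{\pm1\}$. Let $S$ be $G\cap S_n$ or $S_n/\{\pm1\}$
respectively. Let $d=\dim G$, and let $\cF$ be the set of finite subgroups of $S$.
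We denote the trivial subgroup by $e$.

The group $G/S$ acts on $\WW$ through $\Gal$, with kernel of order prime to $p$.
Since $\WW$ is unramified, for each subgroup $B\subseteq G/S$ there is $t\in\WW$
with
\begin{equation}\label{eq:trace}
\sum_{b\in B}b(t)=1.
\end{equation}
So Maschke's averaging argument is available for semilinear actions of $B$. All
group rings over $\WW$ or $\FF_q$ below are twisted by the action on the
coefficients.

\subsection{Coefficient systems}
Consider the category whose objects are the $P\in\cF$ and whose morphisms from $P$
to $P'$ are the elements of $\WW[[(G/P')^P]]$. Composition is the continuous
biadditive extension of the rule
$$
(w'\cdot g'P'')\circ(w\cdot gP')=w\,g(w')\cdot gg'P''.
$$
A \emph{coefficient system} is a contravariant additive functor from this category
to abelian groups. There are finitely many objects up to isomorphism, so
coefficient systems are the right modules over a ring $\cA$. Each closed subgroup
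$H\subseteq G$ defines a coefficient system
$$
M_H(P)=\WW[[(G/H)^P]].
$$
The $M_P$ with $P\in\cF$ are the representable systems, and $M_G$ is constant with
value $\WW$.

The value $M(P)$ of any system is a left module over $\Lambda_P=\WW[[N_G(P)/P]]$.
Put $S_P=N_S(P)/P$, and let $I_P$ be the maximal ideal of $\WW[[S_P]]$. By
\eqref{eq:trace}, the ring $\Lambda_P/I_P\Lambda_P$ is semisimple, and a finitely
generated $\Lambda_P$-module is projective if and only if it is free over
$\WW[[S_P]]$. In particular, finitely generated $\Lambda_P$-modules have
projective covers.

\begin{lem}\label{lem:orbits}
The ring $\cA$ is right Noetherian and every $M_H$ is finitely generated. If $H$ is
finite, then $M_H$ is projective and $\Hom(M_H,M)=M(H\cap S)^H$.
\end{lem}

\begin{proof}
The $N_G(P)$-orbits on $(G/H)^P$ correspond to the $H$-conjugacy classes of
subgroups of $H\cap S$ which are conjugate in $G$ to $P$. There are finitely many,
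so $M_H(P)$ is finitely generated over the Noetherian ring $\Lambda_P$. It follows
that a system is finitely generated exactly when each of its values is. This gives
the first sentence.

Let $H$ be finite and $P=H\cap S$. A subgroup of $S$ lies in $H$ if and only if it
lies in $P$. Hence $M_H$ is the quotient of $M_P$ by the right action of $H/P$, and
$\Hom(M_H,M)=M(P)^{H/P}$. This functor is exact by \eqref{eq:trace}.
\end{proof}

\begin{rem}\label{rem:covers}
We will use minimal resolutions, built as follows. Let $M$ be finitely generated.
For each $P$, divide $M(P)$ by $I_PM(P)$ and by the images of all $M(P')$ with
$|P'|>|P|$. Let $L_P$ be the projective cover of the quotient over $\Lambda_P$.
Choosing lifts $L_P\to M(P)$ gives a map
$$
\cB=\bigoplus_P M_P\otimes_{\Lambda_P}L_P\longrightarrow M,
$$
where $P$ runs over conjugacy classes. It is onto, by Nakayama's lemma and downward
induction on $|P|$. We say that the summand indexed by $P$ has \emph{type} $P$.

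We have $\cB(P)=L_P\oplus\cB(P)'$, where $\cB(P)'$ comes from the summands whose
type has order greater than $|P|$. Two properties will matter.
\begin{enumerate}
\item The kernel of $\cB(P)\to M(P)$ lies in $I_PL_P\oplus\cB(P)'$.
\item Every $\WW[[S_P]]$-map from $\cB(P)'$ to a finitely generated free module
$B$ has image in $I_PB$.
\end{enumerate}
The first holds by construction. For the second, suppose $|P'|>|P|$. Every point of
$(G/P')^P$ has a non-trivial finite stabilizer in $S_P$, because normalizers grow
in finite $p$-groups. A vector of $B$ fixed by such a subgroup is a norm from that
subgroup, and hence lies in $I_PB$.
\end{rem}

\subsection{The length of the minimal resolution}

\begin{thm}\label{thm:algebra}
For every closed subgroup $H\subseteq G$, the system $M_H$ has a resolution of
length at most $d$ by finitely generated projective systems.
\end{thm}

\begin{proof}
Iterate Remark \ref{rem:covers} to obtain a resolution $\cB_\bullet\to M_H$. Put
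$\cB_{-1}=M_H$, and let $\Omega$ be the kernel of $\cB_d\to\cB_{d-1}$. Suppose
$\Omega\neq0$, and choose $P$ of maximal order with $B=\Omega(P)\neq0$. Then
$\cB_{d+1}$ has no summand whose type has larger order. So $\cB_{d+1}(P)$ is free
over $\WW[[S_P]]$.

Let $U\subseteq S_P$ be open, normal and torsion-free. Each $\cB_s(P)$ with
$s\geq0$ is projective over $\WW[[U]]$, since $U$ acts freely on the sets
$(G/P')^P$. The module $M_H(P)$ has projective dimension at most $\dim U\leq d$
over $\WW[[U]]$. Therefore $\cB_d(P)/B$ is projective over $\WW[[U]]$. Thus $B$ is
free over $\WW[[U]]$, and $B\to\cB_d(P)$ splits over $U$.

Next let $Q/P$ be a finite subgroup of $S_P$. Restrict all systems to the ordinary
orbit category of the finite group $Q$. The $\WW$-linear category algebra of this
category is finite over $\WW$, hence Noetherian. For any closed subgroup $H'$, the
restriction of $M_{H'}$ is the inverse limit of the systems
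$$
P'\longmapsto\WW[(G/U'H')^{P'}],
$$
where $U'$ runs over the open normal subgroups of $G$. Each of these is a finite sum
of representable systems, because $G/U'H'$ is a finite $Q$-set. The Pontryagin dual
of the restriction of $M_{H'}$ is therefore a filtered colimit of injective modules
over a Noetherian ring, and so is injective.

Consequently the dual of $\cB_\bullet\to M_H$ restricts to an injective resolution
of an injective module, and it splits. Evaluating at the orbit $Q/P$ shows that the
dual of $B$ is a summand of the dual of $\cB_{d+1}(P)$, equivariantly for the group
$Q/P$. Since $\cB_{d+1}(P)$ is free, hypothesis (b) of Lemma \ref{lem:free} holds.

By that lemma $B$ is free over $\WW[[S_P]]$, and there is a retraction
$r:\cB_d(P)\to B$ over $S_P$. Properties (1) and (2) of Remark \ref{rem:covers} now
give $B=r(B)\subseteq I_PB$. So $B=0$, a contradiction.
\end{proof}

The next result is the algebraic form of the vanishing of the finiteness
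obstruction of a mapping torus.

\begin{cor}\label{cor:free}
If $G$ has $\ZZ_p$ as a quotient, then $M_G$ has a resolution of length $d$ by
finite sums of representable systems.
\end{cor}

\begin{proof}
Let $H$ be the kernel of a surjection $G\to\ZZ_p$. It contains every finite
subgroup, so $M_H$ is constant with value $\WW[[\ZZ_p]]$. Translation by a generator
$\gamma$ of $\ZZ_p$ gives an exact sequence
$$
0\to M_H\xrightarrow{\ \gamma-1\ }M_H\to M_G\to0.
$$
By Theorem \ref{thm:algebra}, both systems have classes in $K_0(\cA)$, and the class
of $M_G$ is zero.

Call a finite sum of representable systems free. Take a projective resolution
$\cB_\bullet$ of $M_G$ of length $d$, and note that $d\geq1$. By adding complexes of
the form $\cB\xrightarrow{=}\cB$, we can make $\cB_0,\dots,\cB_{d-1}$ free in turn.
The class of $\cB_d$ is then a difference of classes of free systems. Hence
$\cB_d\oplus\cB'$ is free for some free $\cB'$. Add the identity of $\cB'$ in
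degrees $d$ and $d-1$.
\end{proof}

\section{Topological resolutions}\label{sec:topology}

We use the language of stable $\infty$-categories \cite{Lurie}. When
$G=\GG_n/\{\pm1\}$, the symbol $E^{hH}$ means the fixed points of the preimage of
$H$ in $\GG_n$.

\subsection{A category of cells}
On the category of orbits $G/U$ with $U$ open there are two presheaves of
$E_\infty$-rings. The first is $\bE(G/U)=E^{hU}$. The second, $R$, sends $G/U$ to
the \'etale extension of the $p$-complete sphere with
$\pi_0=\map_G(G/U,\WW)\cong\WW^U$. By (E4) there is a map $R\to\bE$.

Let $\cM$ be the category of compact $R$-modules in presheaves of spectra. It is
generated as a thick subcategory by the free modules $R[G/U]$ on the representable
presheaves. These satisfy
$$
F(R[G/U],X)=X(G/U),\qquad R[G/U](G/U')=R(G/U')\wedge(G/U)^{U'}_+.
$$
Let $\cC=\mathrm{Pro}(\cM)$. This category is stable and has all limits, so
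idempotents split in its homotopy category. For a closed subgroup $H$, let $[G/H]$
be the pro-object $\{R[G/U]\}_{U\supseteq H}$; it is functorial in the orbit $G/H$.
Let $\cC_0$ be the thick subcategory generated by all the $[G/H]$.

For a pro-object $X=\{X_i\}$ define
$$
\bE(X)=L_{K(n)}\colim_iF(X_i,\bE),
$$
where the mapping spectra are those of $R$-modules. This is an exact contravariant
functor from $\cC$ to $K(n)$-local $E^{hG}$-modules. By (E1),
\begin{equation}\label{eq:realize}
\bE([G/H])\simeq E^{hH}.
\end{equation}

For $P\in\cF$, define the \emph{value} of $X$ at $P$ to be $X(P)=F([G/P],X)$. Small
open subgroups containing $P$ act trivially on $\WW$. So the formula for mapping
spectra of pro-objects gives
\begin{equation}\label{eq:values}
[G/H](P)\simeq\holim_{U\supseteq H}\ \bW\wedge(G/U)^P_+.
\end{equation}
The homotopy groups in this inverse system are finitely generated $\WW$-modules, so
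there are no higher limits. The spectrum \eqref{eq:values} is therefore connective,
with $\pi_0=M_H(P)$. Its integral homology is $M_H(P)$, concentrated in degree
zero, because $H\ZZ$ has finite type and so $H\ZZ\wedge-$ preserves limits of
connective spectra.

Composition of homotopy classes of maps among the $[G/P]$ follows the rule of
Section \ref{sec:algebra}, as one sees on each finite quotient. Thus for
$X\in\cC_0$ we obtain coefficient systems
$$
\underline{\pi}_iX:P\mapsto\pi_iX(P),\qquad \uH_iX:P\mapsto H_i(X(P);\ZZ).
$$
Each $X(P)$ is bounded below, so the Hurewicz theorem applies to it.

\begin{lem}\label{lem:detect}
Let $X\in\cC_0$. If $X(e)\simeq *$, then $\bE(X)\simeq *$. If $H_*X(e)$ is
concentrated in degree zero and has no $p$-torsion, then $E_*\bE(X)$ is
concentrated in even degrees.
\end{lem}

\begin{proof}
For $X\in\cM$, the value $X(e)=\colim_UX(G/U)$ is a stalk of the presheaf $X$.
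Passage to stalks gives a natural map
$$
E\wedge_{E^{hG}}\bE(X)\longrightarrow F_{\bW}(X(e),E).
$$
For $X=R[G/U]$ this is the equivalence (E3). So it is an equivalence on all of
$\cM$.

For $X=\{X_i\}$ in $\cC_0$ and a $\bW$-module $A$, put
$\Phi(X,A)=\colim_iF_{\bW}(X_i(e),A)$. Let $N=E\wedge_{E^{hG}}\bE(X)$. We have
just shown that $N/\mm\simeq\Phi(X,E/\mm)$. If $X=[G/H]$, then $\pi_*\Phi(X,A)$ is
the group of locally constant functions $G/H\to\pi_*A$. By a thick subcategory
argument, two things follow for every $X\in\cC_0$:
\begin{itemize}
\item $\Phi(X,-)$ changes connectivity and coconnectivity by a bounded amount;
\item $\pi_{-s}\Phi(X,H\FF_q)$ is the continuous $\FF_q$-dual of
$H_s(X(e);\FF_p)=\lim_iH_s(X_i(e);\FF_p)$.
\end{itemize}
The Postnikov tower of $E/\mm$ therefore gives a convergent spectral sequence for
$\pi_*(N/\mm)$. Under the first hypothesis $N/\mm\simeq *$, and so $N\simeq *$.
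Under the second, $\pi_*(N/\mm)$ is even. Then $N$ is a $K(n)$-local wedge of copies
of $E$, as in \cite[Proposition 8.4]{HS}, and $E_*N$ is even.

It remains to see that $E\wedge\bE(X)$ is a retract of $E\wedge N$. Let
$\widetilde G\subseteq\GG_n$ be $G$ or its preimage. A continuous section gives a
homeomorphism $\GG_n\cong\GG_n/\widetilde G\times\widetilde G$. Choose a topological
basis of $\map(\widetilde G,\ZZ_p)$ containing $1$. By (E2), this exhibits
$E\wedge E$ as a $K(n)$-local wedge of copies of $E\wedge E^{hG}$, as a module, with
the unit as one summand. Since
$$
E\wedge N\simeq(E\wedge E)\wedge_{E\wedge E^{hG}}(E\wedge\bE(X)),
$$
the claim follows.
\end{proof}

\subsection{Attaching cells}
Let $\cT\subseteq\cC_0$ be the thick subcategory generated by the $[G/P]$ with
$P\in\cF$. Call a retract of a finite sum of these objects \emph{projective}. Every
finitely generated projective system is $\uH_0\sQ$ for a projective object $\sQ$,
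unique up to equivalence. For all $X$ we have
\begin{equation}\label{eq:maps}
[\sQ,X]\cong\Hom(\uH_0\sQ,\underline{\pi}_0X).
\end{equation}

\begin{prop}\label{prop:cells}
Suppose $X\in\cC_0$ has $\uH_*X$ concentrated in degree zero. Let
$\cB_\bullet\to\uH_0X$ be a resolution of length $\ell$ by finitely generated
projective systems. There are cofiber sequences
$$
\sZ_{s+1}\to\sQ_s\to\sZ_s,\qquad 0\leq s\leq\ell,\quad \sZ_0=X,
$$
such that $\sQ_s$ is projective with $\uH_0\sQ_s=\cB_s$, and $\uH_*\sZ_s$ is the
$s$th syzygy, concentrated in degree zero. All values of $\sZ_{\ell+1}$ are
contractible.
\end{prop}

\begin{proof}
Suppose $\sZ_s$ has been constructed. By the Hurewicz theorem,
$\underline{\pi}_0\sZ_s$ is the $s$th syzygy. By \eqref{eq:maps}, the surjection
onto it from $\cB_s$ is induced by a map $\sQ_s\to\sZ_s$. Let $\sZ_{s+1}$ be the
fiber. The long exact sequence in homology completes the induction.
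\end{proof}

\begin{rem}\label{rem:approx}
Every $X\in\cC_0$ receives a map $X'\to X$ from an object of $\cT$ which is an
equivalence on all values. Indeed, such a map induces $F(Y,X')\simeq F(Y,X)$ for
all $Y\in\cT$, so the objects $X$ admitting one form a thick subcategory. This
subcategory contains $[G/H]$: apply Theorem \ref{thm:algebra} and Proposition
\ref{prop:cells}, and take the fiber of $[G/H]\to\Sigma^{\ell+1}\sZ_{\ell+1}$.

The assignment $X\mapsto X'$ is right adjoint to the inclusion of $\cT$, hence
exact. By Lemma \ref{lem:detect}, $\bE(X)\simeq\bE(X')$. In Sections
\ref{sec:first} and \ref{sec:top} we replace every object by this approximation and
work in $\cT$. There an object with contractible values is zero. For finite $H$,
the object $[G/H]$ becomes projective by Lemma \ref{lem:orbits}, and
\begin{equation}\label{eq:mapsH}
\big[[G/H],X\big]\cong\big(\pi_0X(H\cap S)\big)^H.
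\end{equation}
\end{rem}

Call $X\in\cT$ \emph{nonsingular} if $X(P)\simeq *$ for all $P\neq e$. The
nonsingular projective objects correspond to the finitely generated projective
$\Lambda_e$-modules, and maps out of them are computed from $\pi_0X(e)$ alone.

\begin{lem}\label{lem:nonsingular}
Let $X\in\cT$ be nonsingular, with $H_*X(e)$ concentrated in degree zero. Then
$H_0X(e)$ has finite projective dimension over $\Lambda_e$. Suppose its projective
dimension over an open normal torsion-free subgroup of $S$ is at most $\ell$. Then
$X$ is built from nonsingular projective cells in dimensions $0,\dots,\ell$.
\end{lem}

\begin{proof}
Let $\Pi$ be the sum of the $[G/P]$ over conjugacy classes. Then $F(\Pi,X)$ is a
perfect module over $F(\Pi,\Pi)$. By \eqref{eq:values}, $H\ZZ\wedge F(\Pi,\Pi)$ is
the discrete ring $\cA$. So $\uH_0X$ is a perfect $\cA$-module. Its minimal
resolution has only summands of type $e$, and some syzygy is projective. Evaluating
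at $e$ gives the first claim. By Lemma \ref{lem:free}(a), the $\ell$th syzygy is
already projective. Now apply Proposition \ref{prop:cells}.
\end{proof}

\subsection{Resolutions at all heights}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Apply Proposition \ref{prop:cells} to $X=[G/G]$ and the resolution of $M_G$ from
Theorem \ref{thm:algebra}. Applying $\bE$ gives cofiber sequences
$$
\bE(\sZ_s)\to\bE(\sQ_s)\to\bE(\sZ_{s+1}),\qquad \bE(\sZ_0)=E^{hG}.
$$
By Lemma \ref{lem:detect}, $\bE(\sZ_{d+1})\simeq *$ and all these spectra have even
$E_*$-homology. So the sequences are short exact on $E_*$, and we have a
resolution. Its terms $\cE_s=\bE(\sQ_s)$ have the stated form by
\eqref{eq:realize}. For (1), use the resolution of Corollary \ref{cor:free}
instead.

For (2), let $G\subseteq\SS_n$ and $P\in\cF$. Choose a complement $B$ to $N_S(P)$ in
$N_G(P)$. It is cyclic and embeds in $\FF_q^\times$. Put $F=PB$. The indecomposable
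projective $\Lambda_P$-modules are cut out by the idempotents of the characters of
$B$. So each $\cE_s$ is a finite wedge of summands of spectra $E^{hP}$, each having
an eigenspace of $B$ as its homotopy. The trivial eigenspace is $\pi_*E^{hF}$. It
therefore suffices to find a unit $v\in\pi_*E^{hP}$ of even degree on which $B$ acts
by a faithful character. Multiplication by the powers of $v$ then identifies each
of these summands with a suspension of $E^{hF}$.

Let $w=\prod_{g\in P}g(u)\in H^0(P,E_*)$. The homotopy fixed point spectral sequence
for $P$ is annihilated by $|P|$ in positive filtration. It has a horizontal
vanishing line at a finite page \cite[Corollary 4.4 and Proposition 10.10]{Mathew}.
By the Leibniz rule, some power $w^{p^k}$ is a permanent cycle. The group $B$ acts
on $u$ modulo $\mm$ by a faithful character, and hence also on $w^{p^k}$ modulo
$\mm$. Lift $w^{p^k}$ to $\pi_*E^{hP}$, and let $v$ be its projection to the
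eigenspace of that character. The image of $v$ in $E_*$ is a unit. So
multiplication by $v$ is a $P$-equivariant equivalence from a suspension of $E$ to
$E$, and $v$ is a unit.

For (3), consider a resolution of length $\ell$ of the stated kind. Applying $E_0$
gives a bounded exact sequence of pro-free modules, by (E2), and this stays exact
modulo $\mm$. Let $U\subseteq S_n$ be torsion-free, open, and normal in $\GG_n$. It
acts trivially on $E_*/\mm$ and freely on $\GG_n/F$ for finite $F$. Hence each
$E_0\cE_s/\mm$ is $U$-acyclic, and
$$
H^i(U,\map(\GG_n/G,\FF_q))=0\qquad\text{for }i>\ell.
$$
The $U$-orbit of the base point of $\GG_n/G$ is open and closed. So in degree $d$
this group has $H^d(U\cap G,\FF_q)$ as a summand, which is non-zero by Poincar\'e
duality. Thus $\ell\geq d$.
\end{proof}

\section{The duality resolution, first steps}\label{sec:first}

From now on $n=p=2$, and we use the formal group of the curve $y^2+y=x^3$.

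\subsection{The finite subgroups and their normalizers}
We follow \cite[\S2]{BBH}; see also \cite[\S2]{HennCent}. Let $\DD$ be the division
algebra of Hamilton quaternions over $\QQ_2$, and let $\omega=-(1+i+j+k)/2$. Then
$\SS_2$ is the unit group of the maximal order, and
$\GG_2=\DD^\times/\langle-2\rangle$. The subgroups of $\SS_2$ we need are
$C_4=\langle i\rangle$, $Q_8=\langle i,j\rangle$, $C_6=\langle-\omega\rangle$ and
$G_{24}=\langle i,\omega\rangle$. In $\GG_2$ we also have
$$
G_{48}=\langle G_{24},1+i\rangle,\quad G_{12}=\langle-\omega,j-k\rangle,\quad
C_8=\langle1+i\rangle,\quad G_4=\langle-1,j-k\rangle.
$$
These four groups surject onto $\Gal$. They meet $\SS_2$ in $G_{24}$, $C_6$, $C_4$
and $C_2=\{\pm1\}$ respectively.

We apply Section \ref{sec:topology} to
$$
G=\GG_2/\{\pm1\}=\DD^\times/\langle-1,2\rangle.
$$
A bar on a subgroup denotes its image in $G$. Put $C=\bar C_4\cong\ZZ/2$,
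$V=\bar Q_8\cong(\ZZ/2)^2$, and $G_0=\bar\SS_2=S\rtimes C_3$. There is a torsion-free
normal subgroup $K$, a Poincar\'e duality group of dimension $4$, with
\begin{equation}\label{eq:K}
G_0=K\rtimes\bar G_{24},\qquad S=K\rtimes V;
\end{equation}
see \cite{Beaudry} or \cite[\S1.2]{BG}. We abbreviate $\Lambda=\Lambda_e$ and
$I=I_e$. Finally, set
$$
a=-1+2i,\qquad b=jaj^{-1}=-1-2i,\qquad z=ab=5.
$$

\begin{lem}\label{lem:normalizers}
Every finite subgroup of $S$ is conjugate in $G$ to $e$, $C$ or $V$. We have
$$
N_G(V)=\cU_0\times\bar G_{48},\qquad N_G(C)=\cU\rtimes\langle\bar C_8,j\rangle,
$$
where $\cU_0\cong\ZZ_2$ is generated by $z$, and $\cU\cong\ZZ_2^2$ has basis $a,b$.
The group $\bar C_8$ is normal in $N_G(C)$ and centralizes $\cU$.
\end{lem}

\begin{proof}
A finite $2$-subgroup of $\DD^\times$ is cyclic or generalized quaternion. It has
no element of order $8$, since the eighth roots of unity generate an extension of
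$\QQ_2$ of degree $4$. The Skolem--Noether theorem now gives the first claim.

The centralizer of $Q_8$ in $\DD^\times$ is $\QQ_2^\times$, whose image in $G$ is
$1+4\ZZ_2=\cU_0$. The group $\bar G_{48}$ maps isomorphically to the automorphism
group of $Q_8$. This gives $N_G(V)$.

The normalizer of $C_4$ is generated by $\QQ_2(i)^\times$ and $j$. Let
$U_m=1+(1+i)^m\ZZ_2[i]$. Then
$\QQ_2(i)^\times=\langle1+i\rangle\times\langle i\rangle\times U_3$. The logarithm
shows that $U_3\cong\ZZ_2^2$ and that its subgroup of squares is $U_5$. Since
$a=1+(1+i)^3$ lies in $U_3\smallsetminus U_4$ and $ab$ lies in
$U_4\smallsetminus U_5$, the elements $a,b$ form a basis. Take $\cU=U_3$.
\end{proof}

We name four projective objects of $\cT$:
$$
\sO=[G/\bar G_{48}],\qquad\sC=[G/\bar C_8],\qquad
\sP=[G/\bar G_{12}],\qquad\sN=[G/\bar G_4].
$$
The objects $\sP$ and $\sN$ are nonsingular, and $\sC(V)\simeq *$. Let $x$ and $y$ be
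the base cosets of $G/\bar G_{48}$ and $G/\bar C_8$. The three subgroups of order
two in $V$ are conjugate in $\bar G_{48}$, so Lemma \ref{lem:normalizers} gives
\begin{equation}\label{eq:fixed}
H_0\sO(V)=\WW[[\cU_0]]x,\quad H_0\sO(C)=\WW[[\cU]]x,\quad
H_0\sC(C)=\WW[[\cU]]\{y,jy\}.
\end{equation}

Let $\chi$ be a non-trivial character of $C_3$. By Galois descent, the simple
$\Lambda$-modules are the three lines over $\FF_4$ on which $C_3$ acts by $\chi^r$,
for $r=0,1,2$. Let $\cP_r$ be their projective covers. The restriction of $\cP_r$ to
$G_0$ is $\Ind_{C_3}^{G_0}\chi^r$, and
$$
H_0\sP(e)=\cP_0,\qquad H_0\sN(e)=\cP_0\oplus\cP_1\oplus\cP_2.
$$

\begin{rem}\label{rem:L}
The module $H_0\sC(e)$ restricts to $\WW[[G_0/C]]$. Its quotient by $I$ is the
regular representation of $C_3$, so its projective cover is $H_0\sN(e)$. Realize
this cover by a map $\sN\to\sC$, and define $\sL$ by the cofiber sequence
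$$
\sL\to\sN\to\sC\to\Sigma\sL.
$$
The homology of $\sL(e)$ is concentrated in degree zero. Over $G_0$ it is induced
from the sign representation of $C$. We define $\cL=\bE(\sL)$. It is the cofiber of
a map $E^{hC_8}\to E^{hG_4}$.

The systems $M_C$ and $M_{\bar C_8}$ are both projective of type $C$. Their values
at $C$ have dimensions $2$ and $1$ modulo $I_C$, and $\Lambda_C$ has only one simple
module. Hence $[G/C]\simeq\sC\oplus\sC$. The projection $[G/e]\to[G/C]$ induces a
projective cover at $e$, so its fiber is $\sL\oplus\sL$. Therefore
$$
\cL\vee\cL\simeq\cof(E^{hC_4}\to E^{hC_2})\simeq(E\wedge S^{1-\sigma})^{hC_4}.
$$
\end{rem}

\subsection{The bottom three layers}
Put $\sZ_0=[G/G]$ and $\sQ_0=\sO$, and let $\sZ_1$ be the fiber of the projection
$\sQ_0\to\sZ_0$. Its homology is the augmentation kernel
$\Omega\subseteq M_{\bar G_{48}}$, in degree zero.

\begin{lem}\label{lem:omega}
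The projective cover of $\Omega(e)$ is $\cP_0^2$. The element $(a-1)x$ is non-zero
in $\Omega(e)/I\Omega(e)$.
\end{lem}

\begin{proof}
Since $G/\bar G_{48}=S/V$, the long exact sequence in the homology of $S$ identifies
$\Omega(e)/I\Omega(e)$ with the cokernel of $H_1(V,\FF_4)\to H_1(S,\FF_4)$. Under
this identification $(g-1)x$ corresponds to $g$. The reduced norm maps $S$ onto
$\ZZ_2^\times/(\ZZ_2^\times)^2\cong(\ZZ/2)^2$. It kills $V$, is $C_3$-invariant, and
sends $a$ to the non-square $5$. So it suffices to show that the cokernel has
dimension at most two.

By the algebraic duality resolution (\cite{Beaudry}, \cite[\S3.2]{BG}), the kernel
of $\ZZ_2[[\SS_2^1/G_{24}]]\to\ZZ_2$ is generated by one $C_6$-invariant element.
The quotient $\SS_2/\SS_2^1\cong\ZZ_2$ is generated by $\pi=1+2\omega$. So
$\Omega(e)$ is generated over $\WW[[G_0]]$ by that element together with
$(\pi-1)x$. Both are $C_3$-invariant, so they span $\Omega(e)/I\Omega(e)$.
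\end{proof}

The element $(a-1)x\in\Omega(C)$ is $\bar C_8$-invariant. By \eqref{eq:mapsH} it
defines a map
$$
\partial:\sC\to\sZ_1.
$$
We now make the choices leading to the two resolutions of Theorem
\ref{thm:duality}. In each case $\sZ_{s+1}$ is the fiber of $\sQ_s\to\sZ_s$.

\smallskip
\noindent\emph{Case} (A). Let $\sQ_1=\sP\oplus\sP\to\sZ_1$ realize the projective
cover of $\Omega(e)$. Then $\sZ_2(e)$ has homology only in degree zero, and so is
connective. Therefore the composite
$$
\sN\to\sC\xrightarrow{\ \partial\ }\sZ_1\to\Sigma\sZ_2
$$
is null, and $\sC\to\Sigma\sZ_2$ factors through $\Sigma\sL$. Desuspending gives a
map $\sL\to\sZ_2$. Let $\sR$ be the nonsingular projective object corresponding to
the projective cover of the cokernel of $H_0\sL(e)\to H_0\sZ_2(e)$. Lift this cover
to a map $\sR\to\sZ_2$, and put $\sQ_2=\sL\oplus\sR$.

\smallskip
\noindent\emph{Case} (B). By Lemma \ref{lem:omega}, we can extend $\partial$ to a map
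$\sQ_1=\sP\oplus\sC\to\sZ_1$ which is onto $\Omega(e)$. Let $\sQ_2=\sR$ be a
nonsingular projective object, with a map to $\sZ_2$ realizing the projective cover
of $H_0\sZ_2(e)$.

\smallskip
In both cases the $\sZ_s(e)$ for $s\leq3$ have homology concentrated in degree zero
and without $2$-torsion. Minimality of the cover gives
\begin{equation}\label{eq:minimal}
H_0\sZ_3(e)\subseteq H_0\sL(e)\oplus I\cdot H_0\sR(e),
\end{equation}
where the first summand is omitted in case (B).

Let $\sT_0$ be the cofiber of the projection $\sC\to\sO$.

\begin{prop}\label{prop:singular}
In both cases there is a map $\sT_0\to\Sigma^2\sZ_3$ which is an equivalence on the
values at $C$ and $V$.
\end{prop}

\begin{proof}
We first find such a map from $\cof(\partial)$ to $\Sigma^2\sZ_3$. In case (A), take
horizontal cofibers in the homotopy commutative square
$$
\xymatrix{
\sC\ar[r]^{\partial}\ar[d]&\sZ_1\ar[d]\\
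\Sigma\sQ_2\ar[r]&\Sigma\sZ_2.
}
$$
Its vertical maps are equivalences at $C$ and $V$, because $\sN$, $\sR$ and $\sQ_1$
are nonsingular. In case (B), use the composite
$\cof(\partial)\to\Sigma\sZ_2\to\Sigma^2\sZ_3$, whose maps have nonsingular fibers.

It remains to compare $\sT_0$ with $\cof(\partial)$. By \eqref{eq:mapsH}, the
invariant elements $(z-1)x\in\Omega(V)$ and $y+a\,jy\in H_0\sC(C)$ define maps
$\zeta:\sO\to\sZ_1$ and $c:\sC\to\sC$. We have
$$
\partial(y+a\,jy)=(a-1)x+a(b-1)x=(z-1)x.
$$
So the square
$$
\xymatrix{
\sC\ar[r]\ar[d]_c&\sO\ar[d]^{\zeta}\\
\sC\ar[r]^{\partial}&\sZ_1
}
$$
commutes up to homotopy, and it induces a map $\sT_0\to\cof(\partial)$. We check
that this map is a homology isomorphism at $V$ and at $C$.

At $V$ the left column vanishes. The map $\zeta$ is multiplication by $z-1$ from
$\WW[[\cU_0]]$ to its augmentation ideal, which is an isomorphism.

At $C$ we use \eqref{eq:fixed} and the identification
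$\WW[[\cU]]=\WW[[a-1,b-1]]$. The top map is onto, and its kernel is free over
$\WW[[\cU]]$ on $y-jy$. The bottom map sends $y$ to $(a-1)x$ and $jy$ to $(b-1)x$.
By exactness of the Koszul complex, it is onto $\Omega(C)$, and its kernel is free
on $(a-1)jy-(b-1)y$. Finally,
$$
c(y-jy)=(y+a\,jy)-(jy+by)=(a-1)jy-(b-1)y.
$$
So $c$ induces an isomorphism of the two kernels.
\end{proof}

\section{Identifying the top fiber}\label{sec:top}

\subsection{The top cell}
The group $\bar G_{48}$ acts by conjugation on the real quaternions $\HH$. On the
subspace $\HH_0$ of pure quaternions it acts as the rotation group of the
octahedron. The functor $\bar G_{48}/H\mapsto[G/H]$ extends by finite colimits to
finite pointed $\bar G_{48}$-CW complexes. Let $\sT$ be its value on the sphere
$S^{\HH_0}$. By \eqref{eq:realize} and \eqref{eq:values},
$$
\bE(\sT)\simeq F(S^{\HH_0},E)^{hG_{48}},
$$
and $H_*\sT(e)$ is $\WW[[G/\bar G_{48}]]$, concentrated in degree $3$.

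The union of the three coordinate axes in $S^{\HH_0}$ is the cofiber of
$(\bar G_{48}/\bar C_8)_+\to S^0$, and $V$ acts freely on its complement. So we get a
map $\sT_0\to\sT$ which is an equivalence at $C$ and $V$.

\begin{lem}\label{lem:48}
There is an equivalence $\bE(\Sigma^{-3}\sT)\simeq\Sigma^{48}E^{hG_{48}}$.
\end{lem}

\begin{proof}
Let $N=F(S^{\HH},E)$, so that $\bE(\Sigma^{-3}\sT)\simeq\Sigma^4N^{hG_{48}}$. By
\cite[\S13]{BGHS} there is a $G_{24}$-equivariant equivalence of $E$-modules
$\Sigma^{44}E\simeq N$. (This is the calculation by which they prove
$D(E^{hG_{24}})\simeq\Sigma^{44}E^{hG_{24}}$.) Thus some class in
$\pi_{44}N^{hG_{24}}$ maps to a generator of the free $E_0$-module $\pi_{44}N$ of
rank one.

The Galois group acts semilinearly on the $\WW$-module $\pi_*N^{hG_{24}}$. By Galois
descent, $\pi_*N^{hG_{24}}\cong\WW\otimes_{\ZZ_2}\pi_*N^{hG_{48}}$. Since $E_0$ is
local, some class in $\pi_{44}N^{hG_{48}}$ also maps to a generator. Multiplication
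by this class is a $G_{48}$-equivariant equivalence $\Sigma^{44}E\to N$.
\end{proof}

\begin{prop}\label{prop:top}
In both cases there is a cofiber sequence
$$
\Sigma^{-3}\sT\to\sQ_3\to\sZ_3
$$
with $\sQ_3$ nonsingular and $H_*\sQ_3(e)$ concentrated in degree zero.
\end{prop}

\begin{proof}
Let $X$ be the cofiber of the map $\sT_0\to\Sigma^2\sZ_3$ of Proposition
\ref{prop:singular}. It is nonsingular. The homology of $\sT_0(e)$ is concentrated
in degree one, where it is the kernel of a surjection of free $\WW[[K]]$-modules.
So $H_*X(e)$ is concentrated in degree two, and there is an exact sequence
$$
0\to H_0\sZ_3(e)\to H_2X(e)\to H_1\sT_0(e)\to0.
$$
Over $\WW[[K]]$ the right-hand term is projective. The left-hand term is a third
syzygy of $\WW$, so it has projective dimension at most one. By Lemma
\ref{lem:nonsingular}, $X$ is built from nonsingular projective cells in dimensions
$2$ and $3$.

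Since $\sT(e)$ is $2$-connected, $[\Sigma^{-1}X,\sT]=0$. Hence $\sT_0\to\sT$ extends
to a map $\Sigma^2\sZ_3\to\sT$, and the extension is an equivalence at $C$ and $V$.
Let $\Sigma^2\sQ_3$ be its fiber. The claim about $H_*\sQ_3(e)$ follows from the long
exact sequence.
\end{proof}

\subsection{The duality argument}
Put $\sQ_4=\sZ_4=\Sigma^{-3}\sT$. It remains to show that $\sQ_3$ is projective, and
to identify $\sQ_3$ and $\sR$. We do this modulo $2$.

Write $\FF=\FF_4$ and $A=\FF[[G_0]]$, and let $\cD_s=H_0\sQ_s(e)/2$. The modules
$H_0\sZ_s(e)$ have no $2$-torsion, so we have an exact sequence of $A$-modules
\begin{equation}\label{eq:complex}
0\to\cD_4\to\cD_3\to\cD_2\to\cD_1\to\cD_0\to\FF\to0.
\end{equation}
We know the following about its terms.
\begin{itemize}
\item $\cD_0\cong\cD_4\cong\FF[[G_0/\bar G_{24}]]$.
\item $\cD_1\oplus\cD_2$ is the sum of a projective module and one copy of
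$\FF[[G_0/C]]$.
\item $\cD_3$ has finite projective dimension, by Lemma \ref{lem:nonsingular}.
\end{itemize}
Let $\cB$ be the complex $\cD_3\to\cD_2\to\cD_1\to\cD_0$, in homological degrees
$3,\dots,0$. Then \eqref{eq:complex} gives a triangle
$$
\cB\to\FF\xrightarrow{\ \theta\ }\cD_4[4]
$$
in the derived category of $A$.

\begin{lem}\label{lem:theta}
The map $\theta$ is non-zero.
\end{lem}

\begin{proof}
We count dimensions of homology groups of $S$ in a large degree $m$. By Shapiro's
lemma, $H_m(S,\cD_0)\cong H_m(S,\cD_4)\cong H_m(V,\FF)$ has dimension $m+1$.
Likewise $H_m(S,\FF[[G_0/C]])$ has dimension $3$. Filtering $\cB$ by its terms gives
$$
\dim H_m(S,\cB)\leq(m+1)+3.
$$
If $\theta=0$, then $\cB\simeq\FF\oplus\cD_4[3]$. Since $V$ is a retract of $S$ by
\eqref{eq:K}, this would give
$$
\dim H_m(S,\cB)\geq(m+1)+(m-2).
$$
The two inequalities are incompatible for large $m$.
\end{proof}

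\begin{prop}\label{prop:Q3}
In both cases $\sQ_3\simeq\sP\oplus\sP$.
\end{prop}

\begin{proof}
Write $M^*=\mathrm{RHom}_A(M,A)$, made into a complex of left modules by inversion in
$G_0$. Since $A$ is coinduced from $\FF[[K]]$, we have
$$
\Ext_A^*(M,A)\cong\Ext^*_{\FF[[K]]}(M,\FF[[K]]).
$$
So the Noetherian ring $A$ has finite injective dimension on both sides, and
$M\mapsto M^*$ is a duality on the bounded derived category of finitely generated
modules. If $M$ is free over $\FF[[K]]$, then $M^*$ lies in degree zero. A
permutation module $\FF[[G_0/H]]$ with $H$ finite is isomorphic to its dual. By
Poincar\'e duality for $K$, the complex $\FF^*$ is a one-dimensional module in
cohomological degree $4$.

By Lemma \ref{lem:theta} and duality, $\theta^*$ is a non-zero homomorphism from
$\cD_4^*\cong\FF[[G_0/\bar G_{24}]]$ to that one-dimensional module. Both
$\bar G_{24}$ and the pro-$2$-group $S$ must then act trivially on the target, and
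they generate $G_0$. So $\theta^*$ is a non-zero multiple of the augmentation. It
follows that the cohomology of $\cB^*$ is $\Omega(e)/2$, concentrated in degree $3$.

The duals of $\cD_0$, $\cD_1$ and $\cD_2$ lie in degree zero. Hence
$$
\Ext_A^i(\cD_3,A)\cong H^{3+i}(\cB^*)=0\qquad\text{for }i>0.
$$
As $\cD_3$ has finite projective dimension, it is projective. Thus $\cB^*$ is the
termwise dual of $\cB$, and we have an exact sequence
$$
\cD_2^*\to\cD_3^*\to\Omega(e)/2\to0.
$$

By Lemma \ref{lem:omega}, $\cD_3^*\cong(\cP_0/2)^2\oplus J$, where $J$ is projective
and lies in the image of $\cD_2^*$. The composite $\cD_2^*\to\cD_3^*\to J$ is onto,
hence split. Dually, $J^*\to\cD_3\to\cD_2$ has a retraction $r$. The module
$H_0\sL(e)/2\cong\FF[[G_0/C]]$ is generated by a $C$-invariant vector. As in Remark
\ref{rem:covers}, $r$ therefore maps it into $IJ^*$. Now \eqref{eq:minimal} gives
$J^*\subseteq IJ^*$, and so $J=0$.

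Thus $\cD_3\cong(\cP_0/2)^2$. Since $H_0\sQ_3(e)$ has no $2$-torsion, it is free over
$\WW[[S]]$. So it is a projective $\Lambda$-module, and its quotient by $I$
identifies it as $\cP_0^2$. Realizing this isomorphism by a map
$\sP\oplus\sP\to\sQ_3$ gives the equivalence.
\end{proof}

\begin{prop}\label{prop:R}
In case \textup{(A)} we have $\sR\simeq\sP\oplus\sP$. In case \textup{(B)} we have
$\sR\simeq\sP\oplus\sN$.
\end{prop}

\begin{proof}
For a finitely generated $A$-module $M$, let $[M]=\sum_i(-1)^i[H_i(K,M)]$ in the
representation ring of $C_3$ over $\FF$. This class is additive in short exact
sequences. The reduced determinant gives an exact sequence of $A$-modules
$$
0\to\FF[[\ZZ_2]]\to\FF[[\ZZ_2]]\to\FF\to0,
$$
so $[\FF]=0$. Put $\rho=1+\chi+\chi^2$. From \eqref{eq:K} we compute
$$
[\cD_0]=[\cD_4]=1,\qquad[\cP_r/2]=\chi^r+\rho,\qquad\big[\FF[[G_0/C]]\big]=2\rho.
$$
Write $H_0\sR(e)=\bigoplus_r\cP_r^{m_r}$ and $\mu=\sum_rm_r(\chi^r+\rho)$. Exactness
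of \eqref{eq:complex} and Proposition \ref{prop:Q3} give
\begin{align*}
\text{(A)}\qquad&1-2(1+\rho)+(2\rho+\mu)-2(1+\rho)+1=0,\\
\text{(B)}\qquad&1-(1+3\rho)+\mu-2(1+\rho)+1=0.
\end{align*}
So $\mu=2+2\rho$ in case (A), and $\mu=1+5\rho$ in case (B). The classes
$\chi^r+\rho$ are linearly independent. Therefore $(m_0,m_1,m_2)$ is $(2,0,0)$ in
case (A) and $(2,1,1)$ in case (B).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:duality}]
We have constructed cofiber sequences $\sZ_{s+1}\to\sQ_s\to\sZ_s$ for
$0\leq s\leq4$, with $\sZ_0=[G/G]$ and $\sZ_5=0$. The objects $\sQ_0,\dots,\sQ_4$ are
\begin{align*}
\text{(A)}\qquad&\sO,\quad\sP\oplus\sP,\quad\sP\oplus\sL\oplus\sP,\quad
\sP\oplus\sP,\quad\Sigma^{-3}\sT;\\
\text{(B)}\qquad&\sO,\quad\sP\oplus\sC,\quad\sP\oplus\sN,\quad
\sP\oplus\sP,\quad\Sigma^{-3}\sT.
\end{align*}
The values at $e$ of all the $\sZ_s$ and $\sQ_s$ have homology concentrated in degree
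zero and without $2$-torsion. By Lemma \ref{lem:detect}, applying $\bE$ gives
cofiber sequences which are short exact on $E_*$. The terms are identified by
\eqref{eq:realize}, Remark \ref{rem:L} and Lemma \ref{lem:48}.
\end{proof}

If $H\subseteq\GG_2$ is closed and surjects onto $\Gal$, then
$E^{hH}\vee E^{hH}\simeq E^{h(H\cap\SS_2)}$ by \cite[\S1.6]{BG}. The wedge of two
copies of (A) therefore gives the following, where exponents denote wedge sums.

\begin{cor}\label{cor:S2}
There is a resolution
$$
E^{h\SS_2}\to E^{hG_{24}}\to(E^{hC_6})^2\to
(E^{hC_6})^2\vee(E\wedge S^{1-\sigma})^{hC_4}\to(E^{hC_6})^2\to
\Sigma^{48}E^{hG_{24}}.
$$
\end{cor}

\begin{rem}
The terms $\cE_s$ of Corollary \ref{cor:S2} satisfy
$D\cE_s\simeq\Sigma^{-4}\cE_{4-s}$, where $D$ is $K(2)$-local Spanier--Whitehead
duality. Indeed, \cite{BGHS} gives $D(E^{hF})\simeq\Sigma^{44}E^{hF}$ for
$F\subseteq G_{48}$, and $E^{hC_6}$ is $48$-periodic. The same paper gives
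$DE\simeq E\wedge S^{-2-2\sigma}$ as $C_4$-spectra. By Tate vanishing, the dual of
$(E\wedge S^{1-\sigma})^{hC_4}$ is then $(E\wedge S^{-3-\sigma})^{hC_4}$.

This symmetry of the terms is the sense in which (A) is a duality resolution. We
have not shown that its maps can be chosen to be dual to one another. We have also
not computed, above height two, the multiplicities with which the spectra $E^{hP}$
occur in Theorem \ref{thm:general}. By Proposition \ref{prop:cells}, any finite
projective resolution of $M_G$ can be realized, so finding explicit terms is now a
problem in algebra.
\end{rem}

\end{document}
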